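\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}


\title[Invariant algebraic varieties]
{Invariant algebraic varieties of generic polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study invariant algebraic varieties of arbitrary dimension for foliations by curves of complex projective space $\PP^n$. For every $n\geq2$ and every degree $m\geq2$ we prove that the foliations with an invariant variety of dimension $1,\ldots,n-1$ lie in a proper real algebraic subset of coefficient space. Thus all leaves are Zariski dense for an open and dense set of foliations. The corresponding statement for invariant curves is due to Lins Neto and Soares. Varieties of all dimensions had been excluded for very general foliations (Coutinho and Pereira) and on some nonempty open set (Loray and Rebelo). The proof rests on an explicit degree bound for invariant varieties with isolated singularities, which holds in any codimension and allows resonances at the stationary points. We obtain the same genericity statement for polynomial vector fields on $\C^n$ and for foliations of large degree on projective manifolds.

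{\bf AMS classification (2020):} 32M25, 32S65, 34C45, 37F75.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $n\geq2$ and $m\geq2$, and let
\begin{equation}\label{ode}
\dot x=f(x),\qquad x=(x_0,\ldots,x_n)\in\C^{n+1},
\end{equation}
be a differential equation whose entries $f_0,\ldots,f_n$ are homogeneous polynomials of degree $m$. Its solutions project to the leaves of a foliation by curves of $\PP^n$, and every foliation of degree $m$ arises in this way. We write $X_f=\sum f_j\,\partial/\partial x_j$. A {\it variety} will be an irreducible Zariski closed set $V\subseteq\PP^n$. It is {\it invariant} if its homogeneous ideal satisfies
\begin{equation}\label{inv}
X_f(I(V))\subseteq I(V),
\end{equation}
and {\it nontrivial} if $1\leq\dim V\leq n-1$. When there are no nontrivial invariant varieties, every leaf is Zariski dense.

This is known to be the generic situation, but two notions of genericity must be distinguished. A property holds for {\it very general} $f$ if it holds outside a countable union of proper Zariski closed sets; such a union may be dense in the norm topology. It holds on a {\it real Zariski open set} if it holds wherever a certain nonzero polynomial in the real and imaginary parts of the coefficients does not vanish; such a set is open, dense and of full measure. Jouanolou \cite{Jou} proved that a very general foliation of $\PP^2$ has no invariant curve, and Lins Neto \cite{LN} showed that this holds on an open and dense set. Soares \cite{Soa93} proved the density of foliations of $\PP^3$ without invariant curves and surfaces. In arbitrary dimension, Lins Neto and Soares \cite{LNS} excluded invariant {\it curves} on a real Zariski open set, and \.Zo{\l}\c{a}dek \cite{Zol} treated hypersurfaces. Varieties of all dimensions were excluded by Loray and Rebelo \cite{LR} on some nonempty open set, and by Coutinho and Pereira \cite{CP} for very general foliations, also on other projective manifolds. Gehlawat and Nguy\^en \cite{GN} give a recent account. These works leave open whether the foliations without any nontrivial invariant variety contain an open and dense set in every dimension.

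What is missing is a degree bound that persists under perturbation. The familiar bounds concern curves, hypersurfaces, or varieties with special properties such as smooth complete intersections; see Soares \cite{Soa00}, Esteves and Kleiman \cite{EK} and the survey by Corr\^ea \cite{Cor}. Our starting point is the method of Kruff, Llibre, Pantazi and Walcher \cite{KLPW}, which extends \cite{Wal}. They use normal forms to show that only finitely many local invariant hypersurfaces pass through a stationary point whose eigenvalues are, for instance, linearly independent over $\Q$. They then bound degrees by adding local contributions over the invariant lines of a homogeneous vector field. However, three complex numbers can be made linearly dependent over $\Q$ by an arbitrarily small perturbation, and the list of local invariant varieties may then become infinite.

In this paper we answer the question affirmatively, for all $n\geq2$ and $m\geq2$ and with a real Zariski open set. The main observation is that, although the list of local invariant varieties is infinite, the list of their {\it contributions to the degree} is finite. This holds whenever the variety has isolated singularities and no two eigenvalues have a rational ratio, and the contributions are given by finitely many universal formulas. The restriction to isolated singularities is harmless, because it is satisfied by a nontrivial invariant variety of minimal dimension.

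Section \ref{prep} contains the results we quote and introduces a local index for invariant ideals. In section \ref{class} we compute this index and derive an explicit degree bound (Theorem \ref{bound}), followed by a bound that is uniform on a real Zariski open set (Theorem \ref{uniform}). Section \ref{generic} contains the main result for projective space (Theorem \ref{main}) and its counterparts for affine space and projective manifolds (Theorems \ref{affine} and \ref{manifold}). Three proofs of a routine nature are given in the Appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preparations}\label{prep}
The material in this section is essentially known. We arrange it in the form needed later.

\subsection{Basic facts on invariant varieties}
Condition \eqref{inv} makes sense for any Zariski closed set. It means that the affine cone over the set is preserved by the local flow of \eqref{ode}.

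\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item Intersections, irreducible components and singular loci of invariant closed sets are invariant. Every nontrivial invariant variety contains a nontrivial invariant variety with at most isolated singularities.
\item Let $Y,Y'\subseteq\PP^n$ be Zariski closed, and let $k$ and $D$ be given. The vector fields $f$ of degree $m$ that admit an invariant variety $V$ with $V\subseteq Y$, $V\not\subseteq Y'$, $\dim V=k$ and $\deg V\leq D$ form a constructible set.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (a) holds because the flow consists of local biholomorphisms. For the second, take an invariant subvariety of minimal positive dimension. Its singular locus is invariant and of smaller dimension, hence finite. Part (b) is proved in subsection \ref{appa}.
\end{proof}

We will combine part (b) with the following results. Recall that a Zariski dense constructible subset of a vector space contains a nonempty Zariski open set. It therefore meets every nonempty norm--open set, and it is not contained in a countable union of proper Zariski closed sets.

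\begin{proposition}\label{known}
\begin{enumerate}[(a)]
\item (Loray and Rebelo \cite{LR}.) For $n,m\geq2$ there is a nonempty norm--open set of foliations of degree $m$ on $\PP^n$ that have finitely many singular points and only dense leaves.
\item (Coutinho and Pereira \cite[Theorem 1.1]{CP}.) Let $Y$ be a smooth projective variety of dimension at least two, $\mathcal L$ an ample line bundle, and $r$ sufficiently large. Then a very general section of $T_Y\otimes\mathcal L^{\otimes r}$ leaves no proper subvariety of positive dimension invariant.
\item (Jaoui \cite[Theorem A]{Jao}, building on work of Coutinho.) For $n,m\geq2$, a very general polynomial vector field of degree at most $m$ on $\C^n$ has no invariant algebraic curve.
\end{enumerate}
\end{proposition}
The theorem quoted in (c) asserts strong minimality. This implies the statement given here, since the solutions lying on an invariant curve would form an infinite definable set with infinite complement.

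\subsection{A local index for invariant ideals}\label{indexsec}
The following construction is a version, for derivations, of the equivariant multiplicity of Joseph and Rossmann; see \cite{Ros,Bri}.

Let $A$ be a Noetherian $\C$--algebra, and let $I$ be an ideal such that $A/I$ has a finite resolution $F_\bullet$ by finitely generated free modules. This is always the case in polynomial rings and in regular local rings. Let $\delta$ be a $\C$--derivation of $A$ with $\delta(I)\subseteq I$. A {\it lift} of $\delta$ is a family of $\C$--linear maps $\nabla_j:F_j\to F_j$ that commute with the differentials, induce $\delta$ on $A/I$, and satisfy
\[
\nabla_j(aw)=\delta(a)w+a\nabla_j(w),\qquad a\in A,\ w\in F_j.
\]
Lifts exist: by exactness one can define $\nabla_j$ on a basis, inductively in $j$, and extend it by this rule. Let $M_j$ be the matrix whose columns are the images of the basis elements.

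\begin{definition}\label{phidef}
Let $c\geq1$, and let $\pp$ be a prime ideal with $\delta(A)\subseteq\pp$. We set
\begin{equation}\label{phi}
\Phi_c(I,\delta;\pp):=\frac{(-1)^c}{c!}\sum_j(-1)^j\tr\,(M_j^c)\ \bmod\pp\quad\in A/\pp.
\end{equation}
\end{definition}

The condition $\delta(A)\subseteq\pp$ says that the vector field $\delta$ vanishes on the zero set of $\pp$. It ensures that $\nabla_j$ induces an $A/\pp$--linear map on $F_j/\pp F_j$.

\begin{lemma}\label{philem}
\begin{enumerate}[(a)]
\item The element \eqref{phi} does not depend on the resolution, the bases or the lift. In particular it may be computed after localization or completion at $\pp$.
\item If $\pp\subseteq\mathfrak q$ are prime, then $\Phi_c(I,\delta;\mathfrak q)$ is the residue class of $\Phi_c(I,\delta;\pp)$.
\item If $\delta_1$ and $\delta_2$ preserve $I$ and map $A$ into $\pp$, then $\Phi_c(I,s\delta_1+t\delta_2;\pp)$ is a form of degree $c$ in $(s,t)\in\C^2$.
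\item If $I\not\subseteq\pp$, then $\Phi_c(I,\delta;\pp)=0$.
\item If $I\subseteq\pp$, the rings $A_\pp$ and $A_\pp/I_\pp$ are regular, and $I_\pp$ has height $c$, then $\Phi_c(I,\delta;\pp)$ is the determinant of $\delta$ on the $c$--dimensional subspace $I_\pp/\pp I_\pp$ of $\pp A_\pp/\pp^2A_\pp$.
\end{enumerate}
\end{lemma}
The proof is given in subsection \ref{appb}.

\subsection{Stationary points in projective space}
A point $p=[v]\in\PP^n$ is {\it stationary} if $f(v)=\gamma v$ for some $\gamma\in\C$. Choose linear coordinates with $v=(1,0,\ldots,0)$ and put $y_j=x_j/x_0$. Near $p$ the foliation is given by
\begin{equation}\label{xi}
\xi=\sum_{j=1}^n\bigl(f_j(1,y)-y_jf_0(1,y)\bigr)\frac{\partial}{\partial y_j}.
\end{equation}
The linear part of $\xi$ is the endomorphism of $\C^{n+1}/\C v$ induced by $Df(v)-\gamma\cdot\mathrm{id}$. We call its eigenvalues $\lambda_1,\ldots,\lambda_n$ the {\it eigenvalues at $v$}, and we call $p$ {\it nondegenerate} if they are all nonzero. Let $R=\sum x_j\,\partial/\partial x_j$, and let $\mm_v\subset\C[x]$ be the maximal ideal of $v$.

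\begin{definition}
Let $V$ be a nontrivial invariant variety of dimension $k$ and codimension $c=n-k$, and let $[v]$ be a nondegenerate stationary point. The {\em index} of $V$ at $v$ is
\[
e(V,v):=\frac{\Phi_c(I(V),X_f-\gamma R;\mm_v)}{\lambda_1\cdots\lambda_n}.
\]
\end{definition}

\begin{lemma}\label{chart}
\begin{enumerate}[(a)]
\item Let $I\subseteq\C[y]$ be the ideal of $V$ in the chart above, and let $\mm=(y_1,\ldots,y_n)$. Then $\lambda_1\cdots\lambda_n\cdot e(V,v)=\Phi_c(I,\xi;\mm)$.
\item One has $e(V,tv)=t^{-k(m-1)}e(V,v)$ for $t\neq0$.
\item Let $h$ be a form of degree $m-1$. Replacing $f(x)$ by $f(x)+h(x)x$ replaces $\gamma$ by $\gamma+h(v)$, and changes neither the eigenvalues nor $e(V,v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\C[x][x_0^{-1}]=\C[y]\otimes\C[x_0^{\pm1}]$ one has $R=x_0\,\partial/\partial x_0$ and
\[
X_f-\gamma R=x_0^{m-1}\xi+\bigl(x_0^{m-1}f_0(1,y)-\gamma\bigr)R.
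\]
Take a resolution of $\C[y]/I$ and a lift of $\xi$ with matrices $M_j(y)$. Tensor with $\C[x_0^{\pm1}]$ and let $R$ act on the second factor. This gives a lift of $X_f-\gamma R$ with matrices $x_0^{m-1}M_j(y)$, whose values at $v$ are $M_j(0)$. Thus (a) holds. In (b) the vector field $\xi$ is multiplied by $t^{m-1}$, and in (c) it does not change, so both follow from (a).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degree bounds for a class of vector fields}\label{class}
The conditions we impose involve only pairs of eigenvalues. Relations among three or more eigenvalues are allowed.

\begin{definition}
Let $f$ be as in \eqref{ode}.
\begin{enumerate}[(a)]
\item The vector field $f$ has {\em property Q} if the eigenvalues at each stationary point are pairwise linearly independent over $\Q$.
\item It has {\em property H} if they are pairwise linearly independent over $\R$, that is, if all stationary points are hyperbolic.
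\item A {\em companion} of $\lambda\in\C^n$ is a vector $\mu=(\sigma(\lambda_1),\ldots,\sigma(\lambda_n))$, with $\sigma:\C\to\C$ a $\Q$--linear map, such that
\[
\Delta_{ij}(\lambda,\mu):=\mu_i\lambda_j-\lambda_i\mu_j\neq0\qquad\text{for all }i\neq j.
\]
\end{enumerate}
\end{definition}
If the $\lambda_i$ are pairwise independent over $\Q$, then each $\Delta_{ij}$ is a nonzero linear function of $\sigma$, so companions exist. If they are pairwise independent over $\R$, then the complex conjugate $\bar\lambda$ is a companion. Property H implies property Q, which in turn implies that the stationary points are nondegenerate and finite in number.

\subsection{The index at an isolated singularity}
Let $\OO=\C[[y_1,\ldots,y_n]]$, with maximal ideal $\mm$. Let $\xi$ be a formal vector field that vanishes at $0$ and whose eigenvalues $\lambda_1,\ldots,\lambda_n$ are pairwise independent over $\Q$. Fix a companion $\mu$ and put
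\[
S=\sum_j\lambda_jy_j\frac{\partial}{\partial y_j},\qquad
T=\sum_j\mu_jy_j\frac{\partial}{\partial y_j},\qquad
\pp_i=(y_j:\ j\neq i).
\]
After a formal change of coordinates, $\xi$ is in Poincar\'e--Dulac normal form. This means that $\xi-S$ is a formal linear combination of terms $y^a\,\partial/\partial y_l$ with $|a|\geq2$ and $\sum a_j\lambda_j=\lambda_l$. Parts (a) and (c) of the next lemma are familiar consequences; compare \cite{KLPW,LNS,Wal}.

\begin{lemma}\label{nf}
Let $\xi$ be in normal form.
\begin{enumerate}[(a)]
\item Every $\xi$--stable ideal of $\OO$ is stable under $S$ and $T$.
\item The derivation $\delta_i:=\mu_i\xi-\lambda_iT$ maps $\OO$ into $\pp_i$. Its eigenvalues on $\pp_i\OO_{\pp_i}/\pp_i^2\OO_{\pp_i}$ are the $n-1$ constants $\Delta_{il}(\lambda,\mu)$, $l\neq i$.
\item The $\xi$--stable prime ideals of dimension one are precisely $\pp_1,\ldots,\pp_n$.
\end{enumerate}
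\end{lemma}
\begin{proof}
(a) On $\OO/\mm^r$ the map $\xi-S$ is nilpotent and commutes with the semisimple map $S$. Hence $S$ acts there as a polynomial in $\xi$. The map $T$ acts as $\sigma(\nu)$ on the eigenspace of $S$ with eigenvalue $\nu$, so it also acts as a polynomial in $\xi$. If $I$ is $\xi$--stable, then $S$ and $T$ preserve every $I+\mm^r$, and hence $I=\bigcap_r(I+\mm^r)$.

(b) No term $y_i^r\,\partial/\partial y_l$ with $r\geq2$ occurs in $\xi$, because $r\lambda_i\neq\lambda_l$. Thus $\delta_i(y_l)$ is the sum of $\Delta_{il}y_l$ and nonlinear terms in $\pp_i$. Since $\Delta_{ii}=0$, we get $\delta_i(\OO)\subseteq\pp_i$. The $y_l$ with $l\neq i$ form a basis of $\pp_i\OO_{\pp_i}/\pp_i^2\OO_{\pp_i}$ over $\C((y_i))$. Modulo $\pp_i^2$, the nonlinear terms of $\delta_i(y_l)$ are multiples of monomials $y_i^ry_j$ with $r\geq1$ and $\lambda_l=r\lambda_i+\lambda_j$. For these one has $\mathrm{Re}(\lambda_j/\lambda_i)<\mathrm{Re}(\lambda_l/\lambda_i)$. If the basis is ordered by these real parts, the matrix of $\delta_i$ is triangular with diagonal entries $\Delta_{il}$.

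(c) The first sentence in the proof of (b) shows that each $\pp_i$ is stable. Conversely, let $\pp$ be a stable prime of dimension one. The Jacobian matrix of a set of generators has rank $n-1$ over the fraction field of $\OO/\pp$. By (a), its kernel contains $(\lambda_jy_j)_j$ and $(\mu_jy_j)_j$. Therefore $\Delta_{ij}y_iy_j\in\pp$ for all $i\neq j$, and $\pp$ contains all variables but one.
\end{proof}

We now introduce the finite list of possible indices.

\begin{definition}
A {\em pattern} $\tau$ of dimension $k$ consists of a possibly empty set $L\subseteq\{1,\ldots,n\}$ and, for each $i\in L$, a set $J_i\subseteq\{1,\ldots,n\}\setminus\{i\}$ with $k-1$ elements. We associate with it the rational function
\begin{equation}\label{eps}
\varepsilon_\tau(\lambda,\mu):=\sum_{i\in L}\frac1{\lambda_i}\prod_{j\in J_i}\frac{\mu_i}{\Delta_{ij}(\lambda,\mu)}.
\end{equation}
\end{definition}

The next statement is the central step. Its proof recovers the index from the $n$ coordinate axes, in the spirit of localization to one--dimensional orbits for torus actions \cite{Bri,GKM}.

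\begin{proposition}\label{local}
Let $f$ have property Q, and let $V$ be a nontrivial invariant variety of dimension $k$ with at most isolated singularities. Let $[v]$ be a stationary point with eigenvalues $\lambda$, and let $\mu$ be a companion of $\lambda$. Then $e(V,v)=\varepsilon_\tau(\lambda,\mu)$ for some pattern $\tau$ of dimension $k$.
\end{proposition}
\begin{proof}
Bring the vector field \eqref{xi} into normal form, let $I\subseteq\OO$ be the ideal generated by that of $V$, and put $c=n-k$. If $[v]\notin V$, take $L=\emptyset$. Otherwise, since the local rings of $V$ are excellent, $\OO/I$ is equidimensional of dimension $k$ and regular at all primes other than $\mm$.

By Lemma \ref{nf}(a) and Lemma \ref{philem}(c),
\[
\Psi(s,t):=\Phi_c(I,s\xi+tT;\mm)
\]
is a well defined form of degree $c$. By Lemma \ref{chart}(a) we have to compute $\Psi(1,0)$.

We first evaluate $\Psi$ at $(\mu_i,-\lambda_i)$. By Lemma \ref{nf}(b) and Lemma \ref{philem}(b), this value is the residue class of $\Phi_c(I,\delta_i;\pp_i)$. Let $L=\{i:\ I\subseteq\pp_i\}$. For $i\notin L$ the value is zero by Lemma \ref{philem}(d). For $i\in L$, Lemma \ref{philem}(e) applies, because $\pp_i\neq\mm$. It shows that $\Phi_c(I,\delta_i;\pp_i)$ is a product of $c$ of the $n-1$ eigenvalues $\Delta_{ij}$. Let $J_i$ be the set of the remaining $k-1$ indices. Then
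\begin{equation}\label{nodes}
\Psi(\mu_i,-\lambda_i)=\prod_{j\notin J_i\cup\{i\}}\Delta_{ij}\qquad\text{for }i\in L.
\end{equation}

The $n$ points $[\mu_i:-\lambda_i]\in\PP^1$ are distinct, and $s^{k-1}\Psi(s,t)$ is a form of degree $n-1$. Lagrange interpolation gives
\[
s^{k-1}\Psi(s,t)=\sum_{i=1}^n\mu_i^{k-1}\,\Psi(\mu_i,-\lambda_i)\prod_{j\neq i}\frac{s\lambda_j+t\mu_j}{\Delta_{ij}}.
\]
Put $(s,t)=(1,0)$, insert \eqref{nodes} and divide by $\lambda_1\cdots\lambda_n$. The result is \eqref{eps}.
\end{proof}

\subsection{An explicit degree bound}
For each stationary point $p$ we choose a representative $v_p$, with $f(v_p)=\gamma_pv_p$ and eigenvalues $\lambda_p=(\lambda_{p,1},\ldots,\lambda_{p,n})$. The following identity takes the place of the B\'ezout count in \cite{KLPW}. It is a residue formula of the type of Bott and of Carrell and Lieberman \cite{CL}. We give a direct proof, which allows arbitrary singularities.

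\begin{proposition}\label{global}
Let all stationary points of $f$ be nondegenerate, and let $V$ be a nontrivial invariant variety of dimension $k$. Then, for every form $h$ of degree $m-1$,
\[
\sum_p e(V,v_p)\,\bigl(\gamma_p+h(v_p)\bigr)^k=(-1)^k\deg V.
\]
\end{proposition}
\begin{proof}
(i) The left side is a polynomial in $h$, so we may assume that all $\gamma_p+h(v_p)$ are nonzero. By Lemma \ref{chart}(c) we may then assume that $h=0$ and all $\gamma_p\neq0$. Now $f$ vanishes only at $0$. The zeros of $g(x):=f(x)-x$ are the origin, where $\det Dg=(-1)^{n+1}$, and $m-1$ points on each line $\C v_p$. At such a point $u$, the eigenvalues of $Dg(u)$ are $m-1$ and the eigenvalues at $u$. Thus all zeros of $g$ are simple, and none lies at infinity. In this situation the Euler--Jacobi formula \cite[Chapter 5, \S2]{GH} states that
\begin{equation}\label{ej}
\sum_{g(u)=0}\frac{G(u)}{\det Dg(u)}=0\qquad\text{for all }G\in\C[x]\text{ with }\deg G<(n+1)(m-1).
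\end{equation}

(ii) Take a finite graded free resolution $F_\bullet$ of $\C[x]/I(V)$, and let $a_{jl}$ be the degrees of the elements of a homogeneous basis of $F_j$. Multiplying each homogeneous element by its degree defines a lift of $R$, with matrices $D_j=\mathrm{diag}(a_{jl})_l$. A lift of $X_f$ can be chosen to raise degrees by $m-1$. The $(r,l)$ entry of its matrix $M_j$ is then homogeneous of degree $a_{jl}-a_{jr}+m-1$. With $c=n-k$, put
\[
G:=\frac{(-1)^c}{c!}\sum_j(-1)^j\tr\,\bigl((M_j-D_j)^c\bigr).
\]
Each trace is a sum of products of $c$ entries along closed cycles of indices. Along such a cycle the differences $a_{jl}-a_{jr}$ cancel. Hence $\deg G\leq c(m-1)$, and \eqref{ej} applies.

(iii) The $(r,l)$ entry of $M_j(0)$ vanishes unless $a_{jr}=a_{jl}+m-1>a_{jl}$. So $M_j(0)-D_j$ is triangular with diagonal $-D_j$ when the basis is ordered by degree, and
\[
G(0)=\frac1{c!}\sum_{j,l}(-1)^ja_{jl}^c.
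\]
The Hilbert series of $V$ gives $\sum_{j,l}(-1)^jt^{a_{jl}}=(1-t)^cP(t)$, where $P$ is a polynomial with $P(1)=\deg V$. Substituting $t=\exp(s)$ and comparing the coefficients of $s^c$, we find $G(0)=(-1)^c\deg V$. Thus the origin contributes $(-1)^{k+1}\deg V$ to \eqref{ej}.

(iv) At a zero $u\neq0$ of $g$ on $\C v_p$, one has $G(u)=\Phi_c(I(V),X_f-R;\mm_u)$. The contribution of $u$ is therefore $e(V,u)/(m-1)$, and $e(V,u)=\gamma_p^k\,e(V,v_p)$ by Lemma \ref{chart}(b). Summation gives the assertion.
\end{proof}

\begin{theorem}\label{bound}
Let $f$ have property Q, and let $V$ be a nontrivial invariant variety of dimension $k$ with at most isolated singularities.
\begin{enumerate}[(a)]
\item Choose a companion $\mu_p$ of each $\lambda_p$. Then there are patterns $\tau_p$ of dimension $k$ such that
\begin{equation}\label{formula}
\deg V=(-1)^k\sum_p\varepsilon_{\tau_p}(\lambda_p,\mu_p)\,\bigl(\gamma_p+h(v_p)\bigr)^k
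\end{equation}
for every form $h$ of degree $m-1$. In particular, $\deg V$ belongs to a finite set determined by the numbers $\gamma_p$ and $\lambda_{p,i}$.
\item If $f$ has property H, and $\rho_p:=\min_{i\neq j}\mathrm{dist}(\lambda_{p,j},\R\lambda_{p,i})$, then
\[
\deg V\leq 2n\sum_p\left(\frac{|\gamma_p|}{2\rho_p}\right)^k.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) combines Propositions \ref{local} and \ref{global}. For (b) take $\mu_p=\bar\lambda_p$ and $h=0$. Omitting the index $p$, we have $|\lambda_i|\geq\rho$ and
\[
\frac{|\Delta_{ij}(\lambda,\bar\lambda)|}{|\lambda_i|}=2\,\mathrm{dist}(\lambda_j,\R\lambda_i)\geq2\rho.
\]
So each of the at most $n$ terms in \eqref{eps} has modulus at most $2(2\rho)^{-k}$.
\end{proof}

By Lemma \ref{basic}(a), the existence of a nontrivial invariant variety for a given $f$ with property Q is thus a question about varieties of explicitly bounded degree. The theorem also has a consequence for perturbations.

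\begin{corollary}
The vector fields that have property H and no nontrivial invariant variety form a norm--open set.
\end{corollary}
\begin{proof}
Property H is open, and the bound in Theorem \ref{bound}(b) depends continuously on $f$. Let $f$ have property H and be the limit of vector fields $f_\nu$ with nontrivial invariant varieties $V_\nu$. By Lemma \ref{basic}(a) and Theorem \ref{bound}, we may take the $V_\nu$ of bounded degree and, after passing to a subsequence, of fixed dimension. Since Chow varieties are compact, a subsequence converges to a cycle of that dimension, and the supports converge in the Hausdorff metric. The limit support is invariant for $f$, because flows depend continuously on the vector field.
\end{proof}

\subsection{Uniform bounds in linear families}
The bound in Theorem \ref{bound}(b) blows up where property H fails. To obtain a real Zariski open set we use the exact formula \eqref{formula} instead.

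\begin{definition}\label{flexdef}
Let $\W$ be a vector space of homogeneous vector fields of degree $m$ on $\C^{n+1}$. Let $\W^\circ$ be the Zariski open subset on which the eigenvalues at each stationary point are nonzero and distinct. We call $\W$ {\em flexible} if the following hold.
\begin{enumerate}[(i)]
\item The set $\W^\circ$ is nonempty.
\item Let $f\in\W^\circ$, and let $p\neq q$ be stationary points of $f$. For every index $i$, with at most one exception, there is $g\in\W$ that vanishes at $v_p$ and $v_q$, such that passing from $f$ to $f+tg$ replaces $\lambda_{p,i}$ by $\lambda_{p,i}+t$ and changes no other eigenvalue at $v_p$ or $v_q$.
\end{enumerate}
\end{definition}

We call a set {\it thin} if it is semialgebraic and has empty interior. Finite unions of thin sets are thin, and so are their images under finite algebraic coverings. A thin subset of a vector space lies in the zero set of a nonzero real polynomial.

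\begin{theorem}\label{uniform}
Let $\W$ be flexible. Then there are a number $D$ and a nonempty real Zariski open set $\mathcal U\subseteq\W$ with the following property. Every $f\in\mathcal U$ has property H, and each of its nontrivial invariant varieties with at most isolated singularities has degree at most $D$.
\end{theorem}
\begin{proof}
(i) Choose a linear form $\alpha$ that vanishes at no stationary point of some element of $\W^\circ$. The same then holds on a nonempty Zariski open set $\W^1\subseteq\W^\circ$, and we normalize $\alpha(v_p)=1$. Let $Z$ be the algebraic set whose points consist of some $f\in\W^1$, a numbering of its stationary points, and a numbering of the eigenvalues at each of them. By the implicit function theorem and the compactness of $\PP^n$, the map $Z\to\W^1$ is a finite unramified covering. So $Z$ is smooth and has finitely many connected components, and $\gamma_p$ and $\lambda_{p,i}$ are regular functions on $Z$. Definition \ref{flexdef}(ii) implies that
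\begin{equation}\label{subm}
Z\to\PP^{n-1}\times\PP^{n-1},\qquad z\mapsto\bigl([\lambda_p(z)],[\lambda_q(z)]\bigr)
\end{equation}
is a submersion for $p\neq q$. In particular each ratio $\lambda_{p,i}/\lambda_{p,j}$ with $i\neq j$ is an open map, so property H fails only on a thin set.

(ii) For a collection $\tau=(\tau_p)$ of patterns of a common dimension $k$, define
\[
\Sigma_\tau(z,w):=\sum_p\varepsilon_{\tau_p}\bigl(\lambda_p(z),\overline{\lambda_p(w)}\bigr),\qquad
d_\tau(z):=(-1)^k\sum_p\varepsilon_{\tau_p}\bigl(\lambda_p(z),\overline{\lambda_p(z)}\bigr)\gamma_p(z)^k.
\]
Suppose that the vector field of $z$ has property H and a nontrivial invariant variety $V$ with at most isolated singularities. Apply \eqref{formula} with $h=t\alpha^{m-1}$, and compare the coefficients of $t^k$ and $t^0$. This shows that, for some $\tau$,
\begin{equation}\label{two}
\Sigma_\tau(z,z)=0\quad\text{and}\quad d_\tau(z)=\deg V.
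\end{equation}
There are finitely many $\tau$ and finitely many components of $Z$. It therefore suffices to fix $\tau$ and a component $Z'$, and to show that either $d_\tau$ is constant on $Z'$, or the conditions $\Sigma_\tau(z,z)=0$ and $d_\tau(z)\in\R$ define a thin subset of $Z'$.

(iii) After clearing denominators, $\Sigma_\tau$ becomes a function on $Z'\times Z'$ that is holomorphic in $z$ and antiholomorphic in $w$. If its restriction to the diagonal is not identically zero, then the zero set of this restriction is thin, and we are done. Otherwise, the identity theorem shows that $\Sigma_\tau=0$ as a meromorphic function on $Z'\times\overline{Z'}$, where the bar denotes the conjugate complex structure. We claim that in this case no $\varepsilon_{\tau_p}(\lambda,\mu)$ depends on $\mu$.

Suppose that $\varepsilon_{\tau_p}$ does, and write it in lowest terms as a quotient $P_1/P_2$ of bihomogeneous polynomials. The irreducible factors of $P_2$ are among the $\lambda_i$ and the $\Delta_{ij}$. Since $\varepsilon_{\tau_p}$ has degree zero in $\mu$, some $\Delta_{ij}$ must divide $P_2$. It does not divide $P_1$.

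By \eqref{subm}, the image of $z\mapsto[\lambda_p(z)]$ on $Z'$ contains a nonempty Zariski open set $\Omega\subseteq\PP^{n-1}$. Let $\Omega^*$ be its complex conjugate. The irreducible hypersurface $\Delta_{ij}=0$ in $\PP^{n-1}\times\PP^{n-1}$ contains the diagonal, so it meets $\Omega\times\Omega^*$. By irreducibility it does so at a point where $P_1\neq0$. Consequently the hypersurface
\[
\Gamma=\Bigl\{(z,w):\ \Delta_{ij}\bigl(\lambda_p(z),\overline{\lambda_p(w)}\bigr)=0\Bigr\}\subset Z'\times\overline{Z'}
\]
has a nonempty open subset along which the summand of $\Sigma_\tau$ with index $p$ has a pole.

For $q\neq p$ and $i'\neq j'$, consider the zero set of $\Delta_{i'j'}(\lambda_q(z),\overline{\lambda_q(w)})$ on $\Gamma$. By \eqref{subm}, it is the inverse image of a set of codimension two under a submersion from $Z'\times\overline{Z'}$ to $(\PP^{n-1})^4$. Hence it is nowhere dense in $\Gamma$. So there is a point of $\Gamma$ at which one summand of $\Sigma_\tau$ has a pole while all others are holomorphic. This contradicts $\Sigma_\tau=0$ and proves the claim.

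(iv) By the claim, each $\varepsilon_{\tau_p}$ is a Laurent polynomial in $\lambda$, and so $d_\tau$ is holomorphic on $Z'$. If it is not constant, it is an open map and takes real values only on a thin set.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generic vector fields}\label{generic}
With the degree bounded, the countably many exceptional conditions reduce to finitely many. We carry this out in three settings.

\subsection{Projective space}

\begin{lemma}\label{flexall}
The space of all homogeneous vector fields of degree $m\geq2$ on $\C^{n+1}$ is flexible.
\end{lemma}
\begin{proof}
For (i) we use Jouanolou's vector field $f(x)=(x_1^m,\ldots,x_n^m,x_0^m)$. It vanishes only at $0$, so every stationary point has a representative with $f(v)=v$. All entries of $v$ are then nonzero, and $\prod v_j^{m-1}=1$. The characteristic polynomial of $Df(v)$ is therefore $t^{n+1}-m^{n+1}$. Hence the eigenvalues at $v$ are $m\omega-1$, with $\omega^{n+1}=1$ and $\omega\neq1$. They are nonzero and distinct.

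For (ii), let $r\in\C^{n+1}$ represent an eigenvector for $\lambda_{p,i}$ in $\C^{n+1}/\C v_p$. For all $i$ but at most one, the vectors $r,v_p,v_q$ are linearly independent. Choose linear forms $a$ and $b$ with
\[
a(v_p)=b(r)=1,\qquad a(v_q)=b(v_p)=b(v_q)=0,
\]
and put $g(x)=a(x)^{m-1}b(x)\,r$. This vector field vanishes to second order at $v_q$. It vanishes at $v_p$ with derivative $x\mapsto b(x)r$. Adding $tg$ thus increases the eigenvalue of $r$ by $t$, and does not change the map induced on the quotient by $\C v_p+\C r$.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{main}
Let $n\geq2$ and $m\geq2$. There is a nonempty real Zariski open set of homogeneous vector fields of degree $m$ on $\C^{n+1}$ whose members have property H and leave no variety invariant other than $\PP^n$ and their stationary points. In particular, the foliations of degree $m$ on $\PP^n$ without nontrivial invariant varieties contain an open and dense set.
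\end{theorem}
\begin{proof}
By Lemma \ref{flexall}, Theorem \ref{uniform} provides $D$ and $\mathcal U$. Let $\mathcal C$ be the set of vector fields with a nontrivial invariant variety of degree at most $D$. It is constructible by Lemma \ref{basic}(b), and it misses a nonempty norm--open set by Proposition \ref{known}(a). So its Zariski closure is a proper subset. Removing this closure from $\mathcal U$ leaves a nonempty real Zariski open set.

Suppose that a member $f$ of this set has a nontrivial invariant variety. By Lemma \ref{basic}(a) it has one with at most isolated singularities. The degree of the latter is at most $D$, so $f\in\mathcal C$, a contradiction.

The last assertion follows because the space of foliations is an open subset of the projectivization of a linear quotient of the space of vector fields.
\end{proof}

\subsection{Affine space}
Polynomial vector fields on $\C^n$ of a given degree generically leave the hyperplane at infinity invariant, so they are not covered by Theorem \ref{main}. We apply that theorem to their highest degree terms.

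\begin{theorem}\label{affine}
Let $n\geq2$ and $m\geq2$. There is a nonempty real Zariski open set of polynomial vector fields $g=g^{(0)}+\cdots+g^{(m)}$ on $\C^n$ whose members have no invariant algebraic subvariety of dimension $1,\ldots,n-1$. For these vector fields, every nonconstant solution is Zariski dense in $\C^n$.
\end{theorem}
\begin{proof}
We homogenize $g$ to $f=(0,\sum_jx_0^{m-j}g^{(j)})$. The hyperplane $H_\infty=\{x_0=0\}$ is invariant, and the vector field induced on it is $g^{(m)}$. Let $g^{(m)}(v)=\gamma v$, with eigenvalues $\lambda_1,\ldots,\lambda_{n-1}$ at $v$. Then the eigenvalues of $f$ at $(0,v)$ are $\lambda_1,\ldots,\lambda_{n-1},-\gamma$. Outside a thin set of $g$, the following two conditions hold.
\begin{enumerate}[(i)]
\item The vector field $g^{(m)}$ has no invariant variety in $H_\infty$ of dimension $1,\ldots,n-2$.
\item At each stationary point of $f$ on $H_\infty$, the eigenvalues are pairwise independent over $\R$.
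\end{enumerate}
For $n\geq3$, Theorem \ref{main} gives (i), and shows that the $\lambda_i$ are pairwise independent over $\R$. For $n=2$, condition (i) is empty, and $\lambda_1\neq0$ on a nonempty Zariski open set, as the example in Lemma \ref{flexall} shows. It remains to consider the ratios $\gamma/\lambda_i$. They are regular functions on the covering from step (i) in the proof of Theorem \ref{uniform}, formed for $g^{(m)}$. Adding $h(x)x$ to $g^{(m)}$ changes $\gamma$ but not $\lambda_i$. So these functions are nowhere locally constant, and they are real only on a thin set.

Now let $g$ satisfy (i) and (ii), and let $V\subset\PP^n$ be the closure of an irreducible invariant subvariety of $\C^n$ of dimension $k$, with $1\leq k\leq n-1$. The components of $V\cap H_\infty$ are invariant and have dimension $k-1$. By (i) we get $k=1$, and $V$ meets $H_\infty$ only in stationary points.

We bound $\deg V$ as in \cite[Proposition 1]{KLPW}. By Lemma \ref{nf}(c), exactly $n$ invariant formal curves pass through a stationary point on $H_\infty$, and they are smooth with independent tangents. By the same lemma applied within $H_\infty$, precisely $n-1$ of them lie in $H_\infty$. So $V$ has at most one branch at this point, and this branch is transversal to $H_\infty$. Hence $\deg V$ is at most the number of stationary points on $H_\infty$, which is $(m^n-1)/(m-1)$ by B\'ezout's theorem.

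By Lemma \ref{basic}(b) with $Y'=H_\infty$, the vector fields $g$ with an invariant curve of at most this degree form a constructible set. By Proposition \ref{known}(c) this set is not Zariski dense. Removing its closure completes the proof.
\end{proof}

\subsection{Projective manifolds}
Let $Y\subseteq\PP^n$ be a smooth variety of dimension at least two. Let $\W_Y$ be the space of homogeneous vector fields of degree $m$ that leave $Y$ invariant. The following lemma is proved in subsection \ref{appc}.

\begin{lemma}\label{flexY}
For all sufficiently large $m$, the space $\W_Y$ is flexible, and the restriction map $\pi:\W_Y\to H^0(Y,T_Y(m-1))$ is surjective.
\end{lemma}

\begin{theorem}\label{manifold}
For all sufficiently large $m$, there is a nonempty real Zariski open subset of $H^0(Y,T_Y(m-1))$ whose members leave no proper subvariety of $Y$ of positive dimension invariant.
\end{theorem}
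\begin{proof}
Apply Theorem \ref{uniform} to $\W_Y$, obtaining $D$ and $\mathcal U$. Consider the set of $f\in\W_Y$ with an invariant variety $V\subsetneq Y$ of positive dimension and degree at most $D$. It is constructible, and it is not Zariski dense by Proposition \ref{known}(b) and the surjectivity of $\pi$. Let $\mathcal U'$ be the complement of its closure in $\mathcal U$. As in the proof of Theorem \ref{main}, no $f\in\mathcal U'$ has an invariant variety $V\subsetneq Y$ of positive dimension. Choose an affine--linear right inverse of $\pi$ whose image meets $\mathcal U'$. The inverse image of $\mathcal U'$ under this map is the required set.
\end{proof}

\begin{remark}
The open sets in Theorems \ref{main} and \ref{affine} contain dense sets of vector fields with coefficients in $\Q(\sqrt{-1})$. We do not claim that they contain complex Zariski open sets. Nor do the theorems give an open and dense set among vector fields with real coefficients, for which property H can fail on open sets.
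\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}
\subsection{A proof of Lemma \ref{basic}(b)}\label{appa}
The varieties of dimension $k$ and degree at most $D$ are parametrized by a constructible subset of a finite union of Chow varieties. After stratifying the parameter space, they are the reduced fibers of finitely many algebraic families. The Zariski tangent spaces of their affine cones then form a constructible family. By \eqref{inv}, a variety $V$ is invariant if and only if $f(x)$ lies in the Zariski tangent space of the cone at every point $x$ of the cone. This is a constructible condition on the pair $(f,V)$, and so are $V\subseteq Y$ and $V\not\subseteq Y'$. The assertion follows from Chevalley's theorem on projections.

\subsection{A proof of Lemma \ref{philem}}\label{appb}
\begin{enumerate}[1.]
\item Since $A/\pp$ is a domain, we may compute in its fraction field $\kappa$. A lift induces a $\kappa$--linear endomorphism of the complex $F_\bullet\otimes\kappa$. The alternating sum of the traces of its $c$--th power may be computed on the homology of this complex.

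Let $(F_\bullet,\nabla)$ and $(F'_\bullet,\nabla')$ be two choices, and let $u:F_\bullet\to F'_\bullet$ be a homotopy equivalence that induces the identity of $A/I$. Then $u\nabla-\nabla'u$ is an $A$--linear chain map that induces zero on $A/I$. It is therefore homotopic to zero. So $u$ identifies the two endomorphisms of the homology, and the two values of \eqref{phi} agree.

Localization and completion are flat, and they carry a lift to a lift with the same matrices. This proves (a).

\item Part (b) is immediate from \eqref{phi}. Part (c) holds because a linear combination of lifts is a lift of the corresponding combination of derivations. In (d), the localized module is zero and has the zero resolution.

\item In (e), the ideal $I_\pp$ is generated by elements $\varphi_1,\ldots,\varphi_c$ that belong to a regular system of parameters. Write $\delta(\varphi_l)=\sum_rb_{rl}\varphi_r$. The Koszul complex of the $\varphi_l$, with generators $w_1,\ldots,w_c$, resolves $A_\pp/I_\pp$. The derivation of the exterior algebra that extends $\delta$ and sends $w_l$ to $\sum_rb_{rl}w_r$ is a lift. With $B=(b_{rl})$, one has in $\kappa[[s]]$
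\[
\sum_j(-1)^j\tr\exp(sM_j)=\det\bigl(\mathrm{id}-\exp(sB)\bigr)=(-s)^c\det B+O(s^{c+1}).
\]
Comparing the coefficients of $s^c$ gives $\Phi_c(I,\delta;\pp)=\det B$.
\end{enumerate}

\subsection{A proof of Lemma \ref{flexY}}\label{appc}
\begin{enumerate}[1.]
\item For large $m$, Serre's vanishing theorem gives $H^1(Y,\OO_Y(m-1))=0$, and shows that every section of $\OO_Y(m)$ comes from a form of degree $m$. By the Euler sequence, every section of $T_{\PP^n}(m-1)|_Y$ then comes from a homogeneous vector field of degree $m$. This vector field lies in $\W_Y$ if the section is tangent to $Y$. Thus $\pi$ is surjective.

\item The polynomial vector fields that preserve $I(Y)$ form a finitely generated graded $\C[x]$--module. Choose $j$ such that this module and $I(Y)$ are generated in degrees at most $j$, and let $m\geq j+3$. Let $p=[v]\in\PP^n$. In each degree $\geq j$, the values of the module at $v$ fill $\C^{n+1}$ if $p\notin Y$. If $p\in Y$, they fill the tangent space of the cone over $Y$, since the cone is smooth at $v$.

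Let $q\neq p$, and let $a$ be a linear form with $a(v)=1$ that vanishes at $q$. Consider the vector fields
\[
a^{m-j-1}\,b\,w\qquad\text{and, if }p\in Y,\qquad a^{m-j}\varphi\,r.
\]
Here $b$ is a linear form with $b(v)=0$, $w$ is an element of degree $j$ of the module, $\varphi\in I(Y)$ has degree $j$, and $r\in\C^{n+1}$. These vector fields lie in $\W_Y$, vanish at $v$, and vanish to second order at $q$. Their linear parts at $p$ are induced by $x\mapsto b(x)w(v)$ and by $x\mapsto(D\varphi(v)x)\,r$. These span the space $\mathcal E_p$, defined as the space of all endomorphisms of $\C^{n+1}/\C v$ if $p\notin Y$, and of all those that preserve the tangent space of $Y$ if $p\in Y$.

\item Let $f\in\W_Y^\circ$ be stationary at $p$. Its linear part lies in the algebra $\mathcal E_p$, and hence so do the projections onto its eigenspaces. Realizing these projections as in the previous step gives Definition \ref{flexdef}(ii).

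\item For fixed $p$, the $f\in\W_Y$ that are stationary at $p$ form a subspace of codimension $n$ if $p\notin Y$, and of codimension $\dim Y$ if $p\in Y$. Within this subspace, a zero or multiple eigenvalue at $p$ is a proper closed condition, because $\mathcal E_p$ contains invertible elements with distinct eigenvalues. Letting $p$ vary in $\PP^n\setminus Y$ and in $Y$, we see that the pairs $(f,p)$ with such an eigenvalue form a set of dimension less than $\dim\W_Y$. This gives Definition \ref{flexdef}(i).
\end{enumerate}

\end{document}
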